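\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\newtheorem*{main}{Main Theorem}
\newtheorem*{cor}{Corollary}
\newtheorem*{transfer}{Transfer Lemma}
\newtheorem*{term}{Term Lemma}
\newtheorem*{tail}{Tail Lemma}
\newtheorem*{key}{Key Lemma}
\newtheorem*{master}{Master Condition Lemma}
\newtheorem*{thmI}{Coincidence Theorem I}
\newtheorem*{thmII}{Coincidence Theorem II}
\newtheorem*{thmIII}{Coincidence Theorem III}
\newtheorem*{obstruction}{Obstruction Theorem}
\newtheorem*{claim}{Claim}
\newtheorem*{question}{Question}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\FF}{\mathbb F}
\newcommand{\Sb}{\mathbb S}
\newcommand{\TT}{\mathbb T}
\newcommand{\EE}{\mathbb E}
\newcommand{\RR}{\mathbb R}
\newcommand{\XX}{\mathbb X}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\NR}{\mathrm{NR}}
\newcommand{\res}{\mathbin{\upharpoonright}}
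\newcommand{\lt}{{<}}
\newcommand{\lte}{{\le}}

\title{The Measurable and Strongly Compact Cardinals Can Coincide, Even at Measurable Limits}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Over any model of GCH, and for any class of supercompact cardinals, one can force the measurable cardinals to be exactly the members of that class and its measurable limit points, with all of them strongly compact. Nothing is assumed about the other large cardinals of the ground model. In particular, every measurable cardinal can be strongly compact while there are measurable limits of measurable cardinals. The proof forces with reduced powers, so that the extension contains generics over its own ultrapowers. A further theorem shows that generics of this kind cannot remove all the measurable cardinals below a $2^\lambda$-supercompact cardinal $\lambda$.
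\end{abstract}

Magidor \cite{Ma} discovered that the least measurable cardinal can be strongly compact. Kimchi and Magidor \cite{KM} obtained the same for the first $n$ measurable cardinals, for any finite $n$, and Apter and Cummings \cite{AC} published a proof. Refinements by Sargsyan \cite{S} and by Apter, Kaplan and Poveda \cite{AKP} also treat finitely many cardinals. Apter \cite{A} records the problem of making the first $\omega$ measurable cardinals strongly compact, along with the general problem of making the two classes coincide. The theorem of this paper solves both. It applies over every model of GCH, and it retains the measurable limit points.

Recall that $\kappa$ is \emph{$\lambda$-strongly compact} when there is a $\kappa$-complete fine ultrafilter on $P_\kappa\lambda$, and \emph{strongly compact} when this holds for every $\lambda\ge\kappa$. In dealing with proper classes we assume global choice, which can be forced without adding sets.

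\begin{main}
Assume GCH. Let $K$ consist of an arbitrary class of supercompact cardinals together with all of its measurable limit points. There is a class forcing extension satisfying ZFC in which the measurable cardinals are exactly the members of $K$, and every one of them is strongly compact.
\end{main}

Every supercompact cardinal of the ground model may therefore be kept strongly compact. GCH can be arranged beforehand by the usual iteration, which preserves supercompact and measurable cardinals.

The difficulty is that the tasks at different cardinals interfere. Forcing above $\kappa$ is dangerous for $\kappa$. By the superdestructibility theorems of Hamkins \cite{H1} and Hamkins and Shelah \cite{HS}, after small forcing any further nontrivial $\lt\kappa$-closed forcing destroys the strong compactness of $\kappa$. So the forcing above $\kappa$ has to be anticipated below $\kappa$, as in Laver's preparation \cite{L}. But anticipating it produces, below $\kappa$, copies of the measurable cardinals that we mean to keep above $\kappa$. These copies must be destroyed. To lift an embedding, we then need a generic for a poset that destroys the larger members of $K$, and the final model cannot contain one. When there are only finitely many larger members, they can be moved out of the way by one ultrapower each.

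We shall take just one ultrapower, by a measure on $\kappa$ itself, and arrange that the final model contain the required generic over that ultrapower. Several ingredients are borrowed. Combining a supercompactness embedding with a measure of Mitchell order zero is Magidor's idea (see \cite{AC}). Destroying a large cardinal by one factor of a closed poset goes back to Kunen \cite{K}. Forcing over the universe with a poset of an ultrapower occurs in Woodin's method for violating GCH at a measurable cardinal (see \cite{C}), and term forcing is used much as in \cite{H1}. The new point is the Key Lemma below: the generic for a reduced power is generic over the ultrapower of the very model that it creates.

Let us fix some terminology. A poset is \emph{$\alpha$-strategically closed} when the player who moves at even and limit stages can keep a descending sequence going through all stages below $\alpha$. A \emph{projection} is an order-preserving map $\pi$ such that whenever $b\le\pi(a)$ there is $a'\le a$ with $\pi(a')\le b$. Projections send generics to generics. If $\pi(1)=1$, every generic for the target arises in this way in some further extension.

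Suppose that $\gamma<\alpha$ are regular and $\alpha$ is inaccessible. The poset $\NR(\alpha,\gamma)$ adds a nonreflecting stationary subset of $\alpha\cap\mathrm{cof}(\gamma)$. Its nontrivial conditions are the functions $s:\beta+1\to2$, with $\beta<\alpha$, such that $s^{-1}(1)$ consists of ordinals of cofinality $\gamma$ and is nonstationary in every ordinal $\le\beta$ of uncountable cofinality. They are ordered by end-extension. This poset is $\lte\gamma$-directed closed and $\alpha$-strategically closed. Let $\ZZ(\alpha,\gamma)$ consist of the pairs $(s,c)$ where, in addition, $c$ is a closed subset of $\beta+1$ that contains $\beta$ and on which $s$ vanishes. Under end-extension in both coordinates, $\ZZ(\alpha,\gamma)$ is $\lt\alpha$-directed closed, and $(s,c)\mapsto s$ is a projection.

Besides the standard facts about Easton iterations and lifting embeddings, for which see \cite{C}, we use the following.
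\begin{enumerate}
\item (Laver \cite{L}) If $\kappa$ is supercompact, there is $\ell:\kappa\to V_\kappa$ such that for every $x$ and every cardinal $\theta\ge\kappa+|\mathrm{tc}(x)|$, some $\theta$-supercompactness embedding $j$ has $j(\ell)(\kappa)=x$.
\item (Menas \cite{Me}) A measurable limit of strongly compact cardinals is strongly compact.
\item (L\'evy and Solovay \cite{LS}) Forcing of size less than $\alpha$ neither creates nor destroys the measurability of $\alpha$.
\item (Hamkins \cite{H2}) Adding a Cohen real and then forcing with a $\lte\omega_1$-closed poset creates no measurable cardinals.
\item (Easton's lemma) If $\mathbb A$ is $\kappa$-c.c.\ and $\mathbb B$ is $\kappa$-strategically closed, then $\mathbb A$ is $\kappa$-c.c.\ after forcing with $\mathbb B$, and $\mathbb B$ adds no $\lt\kappa$-sequences over the extension by $\mathbb A$.
\item If $\alpha$ is inaccessible, then $\lte\gamma$-closed forcing preserves stationary subsets $S$ of $\alpha\cap\mathrm{cof}(\gamma)$. (Build a descending $\gamma$-sequence through an elementary submodel that is closed under $\lt\gamma$-sequences and whose intersection with $\alpha$ lies in $S$.)
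\end{enumerate}

The proof begins with the means of turning a generic ultrafilter into an actual one. Let $\mu$ be a measure on $\kappa$, and let $\EE$ be a poset. A family $\mathcal G$ of functions from $\kappa$ to $\EE$ is a \emph{virtual generic} for $\EE$ when it is downward directed modulo $\mu$, and for every dense open $D\subseteq\EE$ some $f\in\mathcal G$ has $f(\xi)\in D$ for $\mu$-almost all $\xi$.

\begin{transfer}
Suppose that $\EE$ has a virtual generic with respect to a measure on $\kappa$. Suppose also that $\EE$ forces $\dot U$ to be a fine ultrafilter on the ground model subsets of $P_\kappa\lambda$, containing a piece of every ground model partition into fewer than $\kappa$ pieces. Then $\kappa$ is $\lambda$-strongly compact.
\end{transfer}

\begin{proof}
Put $X$ into $U^*$ when there is $f\in\mathcal G$ such that $f(\xi)\Vdash\check X\in\dot U$ for almost all $\xi$. Since $\mathcal G$ is directed, $U^*$ is a proper fine filter. Given a partition of $P_\kappa\lambda$ into fewer than $\kappa$ pieces, take $f\in\mathcal G$ such that almost every $f(\xi)$ decides which piece lies in $\dot U$. Almost all of these conditions choose the same piece, and that piece is in $U^*$. So $U^*$ is a $\kappa$-complete ultrafilter.
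\end{proof}

Now we define the forcing. Assume that $K$ is nonempty, and let $K_0$ be the class of members of $K$ that are not limit points of $K$. These are supercompact, and every other member of $K$ is a measurable limit of $K_0$. If $\alpha$ is measurable and not in $K$, then $K\cap\alpha$ is bounded in $\alpha$. Fix a function $\ell$ that agrees on the interval $(\sup(K\cap\kappa),\kappa)$ with a Laver function for $\kappa$, for each $\kappa\in K_0$.

The forcing is $\PP*\dot\Sb$. It is defined by a single recursion, which also assigns an ordinal $\theta_\alpha\ge\alpha$ to each \emph{stage} $\alpha$. Here a stage is an inaccessible cardinal that lies above $\theta_\beta$ for every earlier stage $\beta$. A subscript $\delta$ on a poset or generic will mean its restriction to the stages below $\delta$. The exceptions are the iterands $\RR_\alpha$ and $\XX^\eta_\alpha$, and the term poset $\TT_\delta$ defined later. Names for elements of an iterand are always forced outright to belong to it, and are identified when they are forced to be equal.

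The iteration $\PP$ first adds a Cohen real, and has Easton support. It is nontrivial thereafter only at the measurable stages $\alpha\notin K$. There it forces with
\[
\NR(\alpha,\gamma_\alpha)\times\RR_\alpha .
\]
The cardinal $\gamma_\alpha$ is the successor of $\sup((K\cap\alpha)\cup\{\omega_1\})$, computed in $V^{\PP_\alpha}$. The poset $\RR_\alpha$ is $\lt\alpha$-directed closed, and will be specified shortly. We use the same formula to define $\gamma_\kappa$ for $\kappa\in K_0$.

In $V^{\PP}$, each $\eta\in K_0$ has its own Easton support iteration $\QQ^\eta$ along the stages $\alpha>\eta$. At each of them there is a $\QQ^\eta_\alpha$-name $\XX^\eta_\alpha$ for a $\lt\alpha$-directed closed poset. If $\alpha\notin K$, then $\QQ^\eta$ forces with $\XX^\eta_\alpha$. If $\alpha\in K$, then $\XX^\eta_\alpha$ is $\ZZ(\alpha,\eta)$, but $\QQ^\eta$ forces only with $\NR(\alpha,\eta)$. Thus $\QQ^\eta$ destroys the members of $K$ above $\eta$.

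The poset $\FF^\eta$ supplies the missing clubs, without letting the later iterands see them. A condition is a function $p$ whose domain is an Easton set of stages above $\eta$, such that each $p(\alpha)$ is a $\QQ^\eta_\alpha$-name for an element of $\XX^\eta_\alpha$. Absent entries are regarded as trivial. Let $\bar p\in\QQ^\eta$ result from forgetting the clubs at the stages in $K$, and define
\begin{align*}
p'\le p&\iff \bar p'\res\alpha\Vdash p'(\alpha)\le p(\alpha)\text{ for every }\alpha,\\
p'\le^* p&\iff 1\Vdash p'(\alpha)\le p(\alpha)\text{ for every }\alpha.
\end{align*}
We force with $\le$. The map $p\mapsto\bar p$ is a projection from $\FF^\eta$ to $\QQ^\eta$, as one sees by applying the projection from $\ZZ$ to $\NR$ at each stage in $K$.

A condition $r$ in $\Sb$ assigns a condition $r(\eta,\xi)\in\FF^\eta$ to each $\eta\in K_0$ and $\xi<\eta$. Its support is the collection of triples $(\alpha,\eta,\xi)$ with $\alpha\in\mathrm{dom}\,r(\eta,\xi)$. We require that the support be a set, and that for each stage $\delta$ it contain fewer than $\delta$ triples with $\alpha\le\delta$. The order is
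\[
r'\le r\iff
\begin{array}{l}
\text{for every }\eta\in K_0,\text{ we have } r'(\eta,\xi)\le r(\eta,\xi)\\
\text{for all finite }\xi\text{ and all sufficiently large }\xi<\eta.
\end{array}
\]
We call the part of $\Sb$ indexed by $\eta$ its \emph{$\eta$th column}. This column is the reduced power of $\FF^\eta$ modulo the bounded subsets of $\eta$, together with $\omega$ spare copies of $\FF^\eta$. Shifting the spare copies shows that
\begin{equation}\tag{$*$}
\Sb_\delta\times\FF^\eta_\delta\cong\Sb_\delta .
\end{equation}

It remains to specify $\theta_\alpha$, $\RR_\alpha$ and $\XX^\eta_\alpha$. Suppose that $\alpha\notin K$ is a measurable stage and that
\[
\ell(\alpha)=\bigl\langle\theta,\dot\RR,\langle\dot\XX^\eta\mid\eta\in K_0\cap\alpha\rangle\bigr\rangle ,
\]
where $\theta>\alpha$ and the names lie in $V_\theta$. We \emph{accept} this guess, and use its entries as $\theta_\alpha$, $\RR_\alpha$ and $\XX^\eta_\alpha$, provided that doing so makes the following true.
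\begin{enumerate}
\item[(a)] $\PP_\alpha$ forces that $\RR_\alpha$ is a $\lt\alpha$-directed closed poset.
\item[(b)] $\PP_{\alpha+1}*\dot\QQ^\eta_\alpha$ forces that $\XX^\eta_\alpha$ is a $\lt\alpha$-directed closed poset, for each $\eta\in K_0\cap\alpha$.
\item[(c)] $\PP_{\alpha+1}*\dot\Sb_{\alpha+1}$ forces that there is no measurable cardinal in $(\alpha,\theta_\alpha]$.
\end{enumerate}
In every other case $\theta_\alpha=\alpha$, the poset $\RR_\alpha$ is trivial, and $\XX^\eta_\alpha=\ZZ(\alpha,\eta)$.

The posets $\QQ^\eta_{\alpha+1}$, $\FF^\eta_{\alpha+1}$ and $\Sb_{\alpha+1}$ are formed in $V^{\PP_{\alpha+1}}$. They are smaller than the next stage, and the rest of $\PP$ is strategically closed up to that stage, so they do not change later. The recursion is therefore legitimate. By the usual factor argument, each stage $\alpha$ remains inaccessible after $\PP$ and after $\PP*\dot\QQ^\eta_\alpha$. Every $\kappa\in K$ is a stage, since the guesses below $\kappa$ lie in $V_\kappa$. For such $\kappa$, the posets $\PP_\kappa$ and $\QQ^\eta_\kappa$ are $\kappa$-c.c., and $\PP_\kappa*\dot\Sb_{\kappa+1}$ has size $\kappa$.

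Fix a generic $G*g$ for $\PP*\dot\Sb$. Write $\nu(\delta)$ for the least stage $\ge\delta$, or $\infty$ if there is none. Let $\TT_\delta$ consist of the conditions in $\Sb$ supported at stages $\ge\delta$, ordered by $\le^*$ at \emph{every} pair $(\eta,\xi)$.

\begin{term}
In $V[G]$, the poset $\TT_\delta$ is $\lt\nu(\delta)$-closed. If $r\in\Sb_\delta$, $t\in\TT_\delta$ and $s\le r\cup t$, then there is $t'\le^*t$ with $(s\res\delta)\cup t'\le s$. Hence $(r,t)\mapsto r\cup t$ is a projection from $\Sb_\delta\times\TT_\delta$ to $\Sb$. If $\delta$ is a successor ordinal, then $V[G][g]$ has no new $\lt\nu(\delta)$-sequences over $V[G_\delta][g_\delta]$.
\end{term}

\begin{proof}
For closure, take the union of the supports, and in each coordinate take a name for a lower bound.

Given $s\le r\cup t$, let $t'(\eta,\xi)(\alpha)$, for $\alpha\ge\delta$, name $s(\eta,\xi)(\alpha)$ if this is below $t(\eta,\xi)(\alpha)$, and $t(\eta,\xi)(\alpha)$ otherwise. Then $t'\le^*t$. Consider a pair $(\eta,\xi)$ at which $s$ extends $r\cup t$. By induction on $\alpha$, the part of $(s\res\delta)\cup t'$ below $\alpha$ at this pair extends that of $s$, and so forces the first alternative at $\alpha$. Thus $(s\res\delta)\cup t'\le s$.

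If $\delta$ is a successor, then $\Sb_\delta$ belongs to $V[G_\delta]$ and has size less than $\nu(\delta)$. A short sequence of ordinals added by $\Sb_\delta\times\TT_\delta$ has an $\Sb_\delta$-name of size less than $\nu(\delta)$ in the extension by $\TT_\delta$. Neither $\TT_\delta$ nor the rest of $\PP$ adds such a name.
\end{proof}

The same proof applies to any collection of columns, to any truncation of $\Sb$, and to a single $\FF^\eta$ or $\QQ^\eta$. These factorizations also show, by Easton's argument, that the class forcing $\PP*\dot\Sb$ preserves ZFC.

Let $\alpha>\eta$ be a stage. The \emph{tail of $\FF^\eta$ at $\alpha$} is the following poset in the extension by $\QQ^\eta_\alpha$. It consists of the conditions in $\FF^\eta$ supported at stages $\ge\alpha$. We put $x\le y$ when there is $q$ in the generic for $\QQ^\eta_\alpha$ such that $q\cup(\bar x\res\beta)\Vdash x(\beta)\le y(\beta)$ for every $\beta$.

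\begin{tail}
In $V[G]$, suppose that $D$ is a set of fewer than $\alpha$ conditions of the tail at $\alpha$, and that $\dot D$ is a $\QQ^\eta_\alpha$-name for a directed subset of $D$. Then a single condition $t$ of the tail is forced to be a lower bound for $\dot D$.
\end{tail}

\begin{proof}
The domain of $t$ is the union of the domains of the members of $D$. Let $t(\beta)$ name a lower bound for $\{x(\beta)\mid x\in\dot D\}$ whenever that set is directed. By induction on $\beta$, a generic for $\QQ^\eta_\beta$ that contains $\bar t\res\beta$ contains $\bar x\res\beta$ for every $x\in\dot D$. In such an extension the set in question is directed, because $\dot D$ is, and so the induction continues.
\end{proof}

When $\kappa\in K$, the $\kappa$-c.c.\ of $\QQ^\eta_\kappa$ now shows that the tail at $\kappa$ is $\lt\kappa$-directed closed. Also $\FF^\eta$, like $\QQ^\eta$, is $\lte\eta$-directed closed. Write $\Sb=\Sb^{<\kappa}\times\Sb^{\ge\kappa}$ for the division into the columns $\eta<\kappa$ and $\eta\ge\kappa$. Then $\Sb^{\ge\kappa}$ is $\lt\kappa$-directed closed. Indeed, in each column a directed set of size less than $\kappa$ is directed at all finite and all sufficiently large $\xi$.

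The next lemma is the reason for using reduced powers. Notice that its dense sets may be defined from the whole generic, including the column under consideration.

\begin{key}
Suppose that $\kappa\in K_0$ and $\delta>\kappa$. For every sequence $\langle D_\iota\mid\iota<\kappa\rangle$ in $V[G_\delta][g_\delta]$ of dense open subsets of $\FF^\kappa_\delta$, there is $r\in g_\delta$ such that $r(\kappa,\xi)\in\bigcap_\iota D_\iota$ for every infinite $\xi<\kappa$.
\end{key}

\begin{proof}
Work in $V[G_\delta]$, with everything truncated at $\delta$, and fix names $\dot D_\iota$ for dense open sets. Begin with an arbitrary condition $a_0\cup t_0$, where $a_0\in\Sb_{\kappa+1}$ and $t_0\in\TT_{\kappa+1}$. The $\kappa$th column lies wholly in the second part. List in order type $\kappa$ the triples $(a,\xi,\iota)$ with $a\le a_0$ in $\Sb_{\kappa+1}$, $\omega\le\xi<\kappa$ and $\iota<\kappa$. We build a $\le^*$-descending sequence below $t_0$, taking lower bounds at limits.

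Suppose that we have reached $t$ and are given $(a,\xi,\iota)$. Choose $s\le a\cup t$ and $f\le t(\kappa,\xi)$ such that $s\Vdash\check f\in\dot D_\iota$. Let $a'=s\res(\kappa+1)$. The Term Lemma provides $t'\le^*t$ with $a'\cup t'\le s$. Applied to $\FF^\kappa$ alone, it provides $f'\le^*t(\kappa,\xi)$ with $f'\le f$. Obtain $t''$ from $t'$ by replacing its entry at $(\kappa,\xi)$ with $f'$. We still have $t''\le^*t$. The order of $\Sb$ ignores a change at a single infinite $\xi$, so $a'\cup t''$ is equivalent to $a'\cup t'$. It therefore forces that $t''(\kappa,\xi)\in\dot D_\iota$. Continue from $t''$.

Let $t^*$ be a lower bound for the whole sequence. For each $\xi$ and $\iota$, densely many $a'\le a_0$ have the property that $a'\cup t^*$ forces $t^*(\kappa,\xi)\in\dot D_\iota$. Every extension of $a_0\cup t^*$ is compatible with one of these conditions, so $a_0\cup t^*$ forces the same. Thus the conditions which force that they themselves are as required form a dense set.
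\end{proof}

A column $\eta<\kappa$ is not $\lt\kappa$-directed closed above $\kappa$, so the usual master condition argument does not apply to it. We make the argument inside $\FF^\eta$ instead, and use the resulting condition at every $\xi$.

\begin{master}
Let $\kappa\in K$ and $\delta>\kappa$, where either $\kappa\in K_0$ or $\delta=\kappa+1$. Suppose that $j:V[G_\delta]\to M[j(G_\delta)]$ is an elementary embedding with critical point $\kappa$, that $\Sb^{<\kappa}_\delta$ belongs to its target, and that:
\begin{enumerate}
\item $\kappa\notin j(K\cap\kappa)$, and for each $\eta\in K_0\cap\kappa$ the iterand of $j(\QQ^\eta_\kappa)$ at stage $\kappa$ is the tail of $\FF^\eta_\delta$ at $\kappa$;
\item the restriction of $j$ to the union of these tails belongs to $M[j(G_\delta)]$, and has size less than $j(\kappa)$ there.
\end{enumerate}
Regard each $r\in\Sb^{<\kappa}_\delta$ as a condition in $j(\Sb^{<\kappa}_\delta)$ supported at stages $\le\kappa$, by placing its tails at stage $\kappa$. Then there is $m\in j(\Sb^{<\kappa}_\delta)$, supported at stages $\ge j(\kappa)$, such that $r\cup m\le j(r)$ for every such $r$.
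\end{master}

\begin{proof}
Fix $\eta\in K_0\cap\kappa$. A generic for $j(\QQ^\eta_\kappa)$ includes a generic $h$ for $\QQ^\eta_\kappa$ and a generic $k$ for the tail at $\kappa$. If $q\in h$ witnesses $x\le y$ in that tail, then $j(q)=q$ witnesses $j(x)\le j(y)$. So $j[k]$ is a directed subset of the tail of $j(\FF^\eta_\delta)$ at $j(\kappa)$. By the second hypothesis and the Tail Lemma, some condition $m_\eta$ is forced to be a lower bound for it.

For $p\in\FF^\eta_\delta$ we have $j(p)=(p\res\kappa)\cup j(p\res[\kappa,\delta))$. Once $p\res[\kappa,\delta)$ has been placed at stage $\kappa$, it is forced into $k$. Hence $p\cup m_\eta\le j(p)$.

Choose the $m_\eta$ simultaneously in $M[j(G_\delta)]$, and let $m(\eta,\xi)=m_\eta$ for $\eta\in K_0\cap\kappa$ and $\xi<\eta$. At most $\kappa$ pairs are involved, so $m$ is a condition. By our assumption on $\kappa$ and $\delta$, each $r\in\Sb^{<\kappa}_\delta$ is nontrivial at fewer than $\kappa$ pairs. So $j(r)$ is nontrivial at just the same pairs, with entries $j(r(\eta,\xi))$, and $r\cup m\le j(r)$.
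\end{proof}

We can now prove the Main Theorem, in three parts.

\begin{thmI}
Every $\kappa\in K$ is measurable in $V[G][g]$. If $\kappa\in K_0$, there are in addition a normal measure $\mu$ on $\kappa$ and a family $\Sigma$ of functions from $\kappa$ to $\NR(\kappa,\gamma_\kappa)^{V[G_\kappa]}$, directed modulo $\mu$, with the following property. For every sequence $\langle D_\xi\mid\xi<\kappa\rangle$ of dense open subsets of this poset, some $\sigma\in\Sigma$ has $\sigma(\xi)\in D_\xi$ for $\mu$-almost all $\xi$. The same holds in $V[G_\delta][g_\delta]$ for every $\delta>\kappa$.
\end{thmI}

\begin{proof}
By the Term Lemma it suffices to prove this in $V[G_\kappa][g_{\kappa+1}]$. Let $i:V\to N$ be the ultrapower by a normal measure on $\kappa$ such that $\kappa$ is not measurable in $N$. In $N$, then, $\kappa$ is a stage outside $i(K\cap\kappa)$, the iteration $i(\PP_\kappa)$ is trivial at $\kappa$, and no guess is accepted there.

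The quotient $i(\PP_\kappa)/G_\kappa$ is $\kappa^+$-strategically closed in $N[G_\kappa]$, and this model is closed under $\kappa$-sequences in $V[G_\kappa]$. By GCH, the quotient has at most $|i(\kappa^+)|=\kappa^+$ dense sets in $N[G_\kappa]$. We may therefore construct a generic for it in $V[G_\kappa]$, and lift the embedding to $i:V[G_\kappa]\to N_1=N[i(G_\kappa)]$. The model $N_1$ is again closed under $\kappa$-sequences.

For $\eta\in K_0\cap\kappa$, the iteration $i(\QQ^\eta_\kappa)$ forces at stage $\kappa$ with all of $\ZZ(\kappa,\eta)$. This is the tail of $\FF^\eta_{\kappa+1}$ at $\kappa$. So the truncation of $i(\Sb_{\kappa+1})$ at $\kappa+1$ is $\Sb_{\kappa+1}$. The names in the tails may be taken to have rank below $\kappa$, so that $i$ merely moves them from stage $\kappa$ to stage $i(\kappa)$. The Master Condition Lemma thus provides a condition $m$.

Let $\TT\in N_1$ be the term poset for the part of $i(\Sb_{\kappa+1})$ above $\kappa$. It is $\lte\kappa$-closed and has size $i(\kappa)$ in $N_1$. Counting dense sets as before, construct in $V[G_\kappa]$ an $N_1$-generic $z\subseteq\TT$ containing $m$. If $\kappa\in K_0$, construct at the same time $s\subseteq i(\NR(\kappa,\gamma_\kappa))$ such that $z\times s$ is $N_1$-generic.

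The filter $g_{\kappa+1}$ is generic over $V[G_\kappa]$, and so is mutually generic with $z$ and $s$ over $N_1$. By the Term Lemma, the conditions $r\cup t$ with $r\in g_{\kappa+1}$ and $t\in z$ generate an $N_1$-generic $g^*\subseteq i(\Sb_{\kappa+1})$. By the choice of $m$, it contains $i[g_{\kappa+1}]$. So $i$ lifts to
\[
i:V[G_\kappa][g_{\kappa+1}]\to N_1[g^*],
\]
and $\kappa$ is measurable. Let $\mu$ be the normal measure derived from this embedding. Every element of $N_1[g^*]$ has the form $i(f)(\kappa)$, and $s$ is generic over $N_1[g^*]$. Therefore $\Sigma=\{\sigma:\kappa\to\NR(\kappa,\gamma_\kappa)\mid i(\sigma)(\kappa)\in s\}$ is as required.
\end{proof}

\begin{thmII}
Let $\delta$ be a successor ordinal. Every measurable cardinal of $V[G_\delta][g_\delta]$ below $\nu(\delta)$ belongs to $K$. If $\kappa\in K_0\cap\delta$ and $H\subseteq\QQ^\kappa_\delta$ is generic over this model, then $V[G_\delta][g_\delta][H]$ has no measurable cardinals at all in $(\kappa,\nu(\delta))$.
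\end{thmII}

\begin{proof}
We treat the two statements together. Suppose that $\alpha$ is a counterexample to one of them. All the forcing after the initial Cohen real is $\lte\omega_1$-closed, so $\alpha$ is measurable in $V$ by Fact 4. It is inaccessible in every intermediate model. There are three cases.

Suppose first that $\alpha$ is a stage outside $K$. Let $\gamma=\gamma_\alpha$, and let $S\subseteq\alpha\cap\mathrm{cof}(\gamma)$ be the nonreflecting stationary set added by $\PP$. The model in question lies inside an extension of $V[G_\delta]$ by $\Sb_\delta$. When $H$ is present, this follows from $(*)$ and the projection from $\FF^\kappa_\delta$ to $\QQ^\kappa_\delta$. So the model lies inside an extension by $\TT_{\gamma+1}\times\Sb_{\gamma+1}$, truncated at $\delta$. The poset $\RR_\alpha$, the rest of $\PP_\delta$, and $\TT_{\gamma+1}$ together form a $\lte\gamma$-closed forcing, which preserves the stationarity of $S$ by Fact 6. After it, the cofinality of $\alpha$ is at least $\nu(\gamma+1)>|\Sb_{\gamma+1}|$, so $\Sb_{\gamma+1}$ preserves the stationarity of $S$ as well. But a measurable cardinal has no nonreflecting stationary subset.

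Suppose next that $\alpha\in K$, so that $H$ is present and $\alpha>\kappa$. Then $H$ adds a nonreflecting stationary $S\subseteq\alpha\cap\mathrm{cof}(\kappa)$ at stage $\alpha$. Since $\QQ^\kappa_{\alpha+1}$ adds no $\kappa$-sequences, the product of $\TT_{\kappa+1}$ with the rest of $\QQ^\kappa_\delta$ is $\lte\kappa$-closed in $V[G_\delta][H_{\alpha+1}]$. It preserves the stationarity of $S$ and keeps the cofinality of $\alpha$ above $\kappa$. The remaining factor $\Sb_{\kappa+1}$ has size $\kappa$. So $S$ stays stationary, and we have the same contradiction.

Finally, suppose that $\alpha$ is not a stage. Then $\beta<\alpha\le\theta_\beta$ for some stage $\beta<\delta$ at which a guess was accepted. If $H$ is absent, the Term Lemma shows that $\alpha$ is measurable in $V[G_{\beta+1}][g_{\beta+1}]$, contrary to (c). If $H$ is present, then $\beta>\kappa$, and the Term Lemma, applied also to $\QQ^\kappa$, shows that $\alpha$ is measurable in $V[G_{\beta+1}][g_{\beta+1}][H_{\beta+1}]$. Choose $\varepsilon<\beta$ with $K\cap\beta\subseteq\varepsilon$. The posets $\FF^\kappa_{\beta+1}$ and $\QQ^\kappa_{\beta+1}$ differ only below $\varepsilon$. So the quotient of $\FF^\kappa_\varepsilon$ by $H_\varepsilon$, which has size less than $\alpha$, extends $H_{\beta+1}$ to a generic for $\FF^\kappa_{\beta+1}$. By Fact 3, $\alpha$ remains measurable. By $(*)$, the resulting model is an extension of $V$ by $\PP_{\beta+1}*\dot\Sb_{\beta+1}$, and again (c) is contradicted.
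\end{proof}

\begin{thmIII}
Every $\kappa\in K_0$ is strongly compact in $V[G][g]$.
\end{thmIII}

\begin{proof}
Fix $\lambda\ge\kappa$. Let $\delta=\lambda+1$ and $W=V[G_\delta]$. By the Term Lemma, it suffices to show that $\kappa$ is $\lambda$-strongly compact in $W[g_\delta]$. We apply the Transfer Lemma there to
\[
\EE=\NR(\kappa,\gamma_\kappa)^{V[G_\kappa]}\times\QQ^\kappa_\delta .
\]

\begin{claim}
In $W[g_\delta]$ there is a virtual generic for $\EE$.
\end{claim}

\begin{proof}
Take $\mu$ and $\Sigma$ from Coincidence Theorem I. Let $\mathcal G$ consist of the functions
\[
\xi\longmapsto\bigl(\sigma(\xi),\overline{r(\kappa,\xi)}\bigr),\qquad \sigma\in\Sigma,\quad r\in g_\delta .
\]
This family is directed modulo $\mu$. Suppose that $D\subseteq\EE$ is dense and open. For each of the $\kappa$ conditions $s$ in the first factor, the set
\[
D_s=\{p\in\FF^\kappa_\delta\mid (s',\bar p)\in D\text{ for some }s'\le s\}
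\]
is dense and open. By the Key Lemma there is $r\in g_\delta$ with $r(\kappa,\xi)\in\bigcap_sD_s$ for every infinite $\xi$. For these $\xi$, the set of $s'$ with $(s',\overline{r(\kappa,\xi)})\in D$ is dense and open in the first factor. Some $\sigma\in\Sigma$ takes its value in this set for almost all $\xi$, as required.
\end{proof}

Choose a $\beth$-fixed point $\theta$ of cofinality $\omega$, with $\lambda<\theta<\nu(\delta)$, such that the construction below $\delta$ belongs to $V_\theta$. Let $\dot\RR$ be the $\PP_\kappa$-name for
\[
(\PP_\delta/G_\kappa)*(\dot\Sb^{\ge\kappa}_\delta\times\dot\QQ^\kappa_\delta).
\]
For $\eta\in K_0\cap\kappa$, let $\dot\XX^\eta$ name the tail at $\kappa$ of the poset $\FF^\eta_\delta$ of $V^{\PP_\delta}$. In $V$, choose a $\theta$-supercompactness embedding $j:V\to M$ with critical point $\kappa$ such that
\[
j(\ell\res\kappa)(\kappa)=\bigl\langle\theta,\dot\RR,\langle\dot\XX^\eta\mid\eta\in K_0\cap\kappa\rangle\bigr\rangle .
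\]
Note that $V_\theta\subseteq M$ and $j(K\cap\kappa)=K\cap\kappa$. So in the construction as carried out in $M$, the cardinal $\kappa$ is a measurable stage at which a guess may be accepted.

\begin{claim}
The guess at $\kappa$ is accepted in $M$.
\end{claim}

\begin{proof}
Each constituent of $\RR$ is $\lt\kappa$-directed closed, so (a) holds. With this guess, the part of $j(\PP_\kappa)$ through stage $\kappa$ is equivalent to $\PP_\delta*(\dot\Sb^{\ge\kappa}_\delta\times\dot\EE)$.

The poset $\Sb^{\ge\kappa}_\delta\times\EE$ is $\kappa$-strategically closed in $W$. By Easton's lemma it preserves the $\kappa$-c.c.\ of $\QQ^\eta_\kappa$, and adds no $\lt\kappa$-sequences over the extension of $W$ by $\QQ^\eta_\kappa$. So the tails remain $\lt\kappa$-directed closed, which is (b).

For the same reasons, a new $\QQ^\eta_\kappa$-name for an element of the tail is described by an antichain of size less than $\kappa$, with a value for each member, and this description lies in $W$. Mixing these values stage by stage gives a single condition of the tail that is forced to be equivalent to the name. There are fewer than $\kappa$ pairs $(\eta,\xi)$ with $\eta\in K_0\cap\kappa$, so no new sequences of such conditions appear either. It follows that the version of $\Sb_{\kappa+1}$ in $M$ is $\Sb^{<\kappa}_\delta$, up to equivalence of conditions.

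The forcing mentioned in (c) is therefore equivalent to $\PP_\delta*(\dot\Sb_\delta\times\dot\EE)$. The first factor of $\EE$ has size $\kappa$, so by Coincidence Theorem II and Fact 3 this forcing leaves no measurable cardinal in $(\kappa,\theta]$. Since $V_\theta\subseteq M$ and $\theta$ is singular in $M$, the same is true over $M$.
\end{proof}

\begin{claim}
Over $W[g_\delta]$, the poset $\EE$ forces that there is an ultrafilter as in the Transfer Lemma.
\end{claim}

\begin{proof}
Let $e\subseteq\EE$ be any generic over $W[g_\delta]$, and write $g_\delta=g^{<\kappa}\times g^{\ge\kappa}$. Then $G^+=G_\delta*(g^{\ge\kappa}\times e)$ is $V$-generic for the part of $j(\PP_\kappa)$ through stage $\kappa$. The model $M[G^+]$ is closed under $\theta$-sequences in $V[G^+]$, and the next stage of $M$ lies above $\theta$. We force three more times over $W[g_\delta][e]=V[G^+][g^{<\kappa}]$.

First force with $j(\PP_\kappa)/G^+$, and lift $j$ to $V[G_\kappa]$.

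Next consider $(\PP_\delta/G_\kappa)*\dot\Sb^{\ge\kappa}_\delta$. Its generic belongs to $M[G^+]$, and $j\res V_\theta\in M$. So the pointwise image of this generic belongs to $M[j(G_\kappa)]$. It is a directed set of size less than $j(\kappa)$ in a $\lt j(\kappa)$-directed closed poset. Force below a lower bound for it, and lift the embedding to
\[
j:W[g^{\ge\kappa}]\to M[j(G_\delta)][j(g^{\ge\kappa})].
\]

The restriction of $j$ to $V_\theta^W$ can be computed in $M[j(G_\delta)]$ from $j\res V_\theta$, $G_\delta$ and $j(G_\delta)$. So the Master Condition Lemma applies, and gives a condition $m$. For the third step, force below $m$ with the term poset for the part of $j(\Sb^{<\kappa}_\delta)$ above $\kappa$, obtaining $z$. The filters $g^{<\kappa}$ and $z$ are mutually generic over $M[j(G_\delta)][j(g^{\ge\kappa})]$. By the Term Lemma they generate a generic for $j(\Sb^{<\kappa}_\delta)$, and it contains $j[g^{<\kappa}]$. So $j$ lifts to all of $W[g_\delta]$. Let
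\[
U=\{X\in W[g_\delta]\mid X\subseteq P_\kappa\lambda\text{ and }j[\lambda]\in j(X)\}.
\]
This is a fine ultrafilter on the sets of $W[g_\delta]$, and it contains a piece of every partition in that model into fewer than $\kappa$ pieces.

The three extra steps form an iteration in $M[G^+]$ that is $(\theta+1)$-strategically closed there, and hence in $V[G^+]$. It adds no $\theta$-sequences to $V[G^+]$. Since $\Sb^{<\kappa}_\delta$ has size less than $\theta$, it adds none to $V[G^+][g^{<\kappa}]$ either. There are fewer than $\theta$ subsets of $P_\kappa\lambda$ in $W[g_\delta]$, so $U\in W[g_\delta][e]$.
\end{proof}

The Transfer Lemma now shows that $\kappa$ is $\lambda$-strongly compact in $W[g_\delta]$.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
If $\alpha$ is measurable in $V[G][g]$, then by the Term Lemma it is measurable in $V[G_{\alpha+1}][g_{\alpha+1}]$, and so it belongs to $K$ by Coincidence Theorem II. Every member of $K$ is measurable by Coincidence Theorem I. The members of $K_0$ are strongly compact by Coincidence Theorem III. The other members of $K$ are measurable limits of these, and are strongly compact by the theorem of Menas.
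\end{proof}

\begin{cor}
The assertion that every measurable cardinal is strongly compact is consistent with each of the following, relative to the hypothesis indicated.
\begin{enumerate}
\item There are infinitely many measurable cardinals, from infinitely many supercompact cardinals.
\item There is a proper class of measurable cardinals, from a proper class of supercompact cardinals.
\item There is a measurable limit of measurable cardinals, from a measurable limit of supercompact cardinals. A proper class of the latter gives a proper class of the former.
\end{enumerate}
\end{cor}

One would like to go further and keep some cardinal supercompact. The last theorem shows that this would take a different method. The argument above rests on having, inside the final model, a generic extension of a small ultrapower from which the larger measurable cardinals have disappeared. Below a cardinal with a little supercompactness there is no such extension, and indeed no such model of any kind.

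\begin{obstruction}
Suppose that $i$ is the ultrapower embedding by a measure $\mu$ on $\kappa$, and that $\lambda>\kappa$ is $2^\lambda$-supercompact. Then every transitive model $N$ of ZFC with $i(V_\lambda)\subseteq N\subseteq V_\lambda$ has measurable cardinals unbounded in $\lambda$.
\end{obstruction}

\begin{proof}
Let $j:V\to M$ be a $2^\lambda$-supercompactness ultrapower with critical point $\lambda$. Put $N'=j(N)$, $N''=j(N')$ and $M'=j(M)$. Since $N'\cap V_\lambda=N$, the models $N'$ and $N''$ have the same sets of rank below $j(\lambda)$. In $N'$, fix a bijection $b:\rho\to P(\lambda)^{N'}$. Then $\rho<j(\lambda)$ and $|\rho|\le2^\lambda$, so $j\res\rho\in M$. As $M'$ is closed under $j(\lambda)$-sequences in $M$, also $j\res\rho\in M'$.

Both $M$ and $M'$ are closed under $\kappa$-sequences, so their ultrapower maps by $\mu$ are restrictions of $i$. Applying $j$ twice to the hypothesis on $N$, we see that $N''$ contains $i(x)$ for every $x\in M'$ of rank below $j(j(\lambda))$. In particular $i(j\res\rho)\in N''$. For $f:\kappa\to\rho$ we have
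\[
i(j\res\rho)([f]_\mu)=[j\circ f]_\mu=j([f]_\mu).
\]
So $i(j\res\rho)=j\res i(\rho)$, and therefore $j\res\rho\in N''$.

The set $\{\xi<\rho\mid\lambda\in j(b)(j(\xi))\}$ now belongs to $N''$, and hence to $N'$. Its image under $b$ is $\{X\in P(\lambda)^{N'}\mid\lambda\in j(X)\}$. Thus $\lambda$ is measurable in $N'=j(N)$, and the conclusion follows by reflection.
\end{proof}

This theorem concerns only models that contain a small ultrapower. It does not show that a supercompact cardinal contradicts the coincidence of the two classes. That problem remains open, as does the corresponding problem about indestructibility.

\begin{question}
If there is a supercompact cardinal, must some measurable cardinal fail to be strongly compact?
\end{question}

\begin{question}
Can there be infinitely many measurable cardinals, with the strong compactness of every measurable $\kappa$ indestructible by $\lt\kappa$-directed closed forcing?
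\end{question}

\end{document}
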